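\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Existence of 6-chromatic unit distance graphs\\ in hyperbolic planes of arbitrary curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper deals with the Hadwiger--Nelson problem on surfaces of constant negative curvature. It is proved that for every $d>0$, every coloring of the hyperbolic plane in five colors contains two points of the same color at distance $d$. No regularity of the color classes is assumed. Previously, the lower bound for general $d$ was 4. As a consequence, there is a finite 6-chromatic graph that embeds as a unit distance graph for every curvature in an open interval.
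\end{abstract}

\section{Introduction}

Let $\HH$ be the hyperbolic plane of curvature $-1$, and let $|xy|$ denote the distance between its points. Fix $d>0$ and call $x$, $y$ \emph{adjacent} if $|xy|=d$. A coloring is \emph{proper} if adjacent points have different colors, and $\chi(\HH,d)$ is the least number of colors in a proper coloring. After rescaling, this is the chromatic number of the unit distance graph of the plane of curvature $-d^2$. Each $d$ therefore gives a separate problem.

For the Euclidean plane, A.~de~Grey \cite{deGrey} proved $\chi(\RR^2)\ge5$ in 2018. In 2026 the bound $\chi(\RR^2)\ge6$ was obtained by OpenAI \cite{OpenAI} through a reduction to measurable colorings. Reductions of this kind in higher-dimensional Euclidean spaces are due to J.~Davies \cite{Davies} and to M.~Koshelev, A.~Kupavskii and V.~Voronov \cite{KKV}.

Much less is known for curved surfaces. V.~Voronov, A.~Neopryatnaya and E.~Dergachev \cite{VND} constructed 5-chromatic unit distance graphs on spheres of two particular radii. G.~Exoo and D.~Ismailescu \cite{EI} found such a graph in $\HH$ for one particular $d$. The concluding section of \cite{VND} raises the possibility of a 6-chromatic graph on a surface of constant curvature. It also points out the difficulty of finding even a 5-chromatic graph that survives a continuous change of curvature. On two-dimensional spheres, 4-chromatic graphs with this property were recently obtained by D.~Cherkashin and V.~Voronov \cite{CV}. Earlier estimates for $\HH$ are collected in Table~\ref{known}.

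\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
$d$ & Estimate for $\chi=\chi(\HH,d)$ & Source\\ \hline
$d>0$ & $\chi\ge4$ & \cite{Kloeckner}\\ \hline
$d=1.375\dots$ & $\chi\ge5$ & \cite{EI}\\ \hline
$d$ large & at least 6 \emph{measurable} colors & \cite{DG}\\ \hline
$d\le2\ln2$ & $\chi\le9$ & \cite{PP}\\ \hline
$d\to\infty$ & $\chi=O(d)$ & \cite{Kloeckner,PP}\\ \hline
\end{tabular}
\caption{Earlier estimates for the hyperbolic plane.}
\label{known}
\end{table}

Can five colors suffice for any negative curvature at all? We show that they cannot:
\[
\chi(\HH,d)\ge6\qquad\text{for every } d>0
\]
(Theorem~\ref{main}). It follows that a single finite 6-chromatic graph can be embedded for a whole interval of curvatures (Corollary~\ref{interval}).

The plan of the proof is that of \cite{OpenAI}. From that paper we take the passage to weak measurable colorings through an invariant random coloring, the notions of palette, binary point and transition graph, and the extraction of continua arranged along a cycle of colors. Sections 3--5 are a hyperbolic counterpart of that part of \cite{OpenAI}, with countability in place of local finiteness. The use of density points goes back to K.~Falconer \cite{Falconer}. The study of the two sides of a circle around a vertex goes back to work on map-type colorings \cite{Townsend,SV}.

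The first and last steps need different arguments. The reduction in \cite{OpenAI} rests on a rigidity theorem for rotations acting on the group of translations, and $\HH$ has no such group. In Section~2 we work with the noncommutative group of maps $z\mapsto vz+u$ instead. The last step in \cite{OpenAI} uses the fact that six unit chords close up around a unit circle, and ends with an explicit Moser spindle. In Section~6 we give an argument that works whenever the angle of the equilateral triangle is less than $\pi/3$. No result of \cite{OpenAI} is assumed in the proof, and no computation is used.

\section{Reduction to measurable colorings}

We use the upper half-plane model, where
\begin{equation}\label{dist}
\cosh|zw|=1+\frac{|z-w|^2}{2\operatorname{Im}z\operatorname{Im}w}.
\end{equation}
The group $G$ of maps $(u,v):z\mapsto vz+u$, with $u\in\RR$ and $v>0$, acts on $\HH$ simply transitively by isometries. Let $C(x)$ be the circle of radius $d$ about $x$, and let $y_x(\alpha)$ be its point in direction $\alpha$, measured from the horizontal. Then $g\,y_x(\alpha)=y_{gx}(\alpha)$ for $g\in G$.

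A \emph{weak $k$-coloring} is a measurable coloring of $\HH$ in $k$ colors such that $x$ and $y_x(\alpha)$ have different colors for almost all $(x,\alpha)$.

Suppose a topological group acts on a Hilbert space by unitary operators, not necessarily continuously. A vector $f$ is \emph{continuous} if $gf\to f$ as $g\to e$. Such vectors form a closed invariant subspace. Let $\Pi$ be the orthogonal projection onto it. We need a local form of the Alaoglu--Birkhoff argument \cite{AB}.

\begin{prop}\label{ergodic}
For every vector $f$ and every neighborhood $U$ of $e$, the vector $\Pi f$ lies in the closed convex hull $\operatorname{co}_U(f)$ of $\{gf:g\in U\}$.
\end{prop}

\begin{proof}
Since $\Pi f$ is continuous and $U$ may be shrunk, it suffices to treat the case $\Pi f=0$. Let $f_U$ be the element of least norm in $\operatorname{co}_U(f)$. As $U$ shrinks, $\|f_U\|$ increases. By the parallelogram law, $f_U$ converges to a vector $f_0$ lying in all the hulls. For $g\in U$, both $f_0$ and $gf_0$ lie in $\operatorname{co}_{UU}(f)$, so
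\[
\|gf_0-f_0\|^2\le4\bigl(\|f_0\|^2-\|f_{UU}\|^2\bigr).
\]
Thus $f_0$ is continuous. It is also orthogonal to all continuous vectors, so $f_0=0$.
\end{proof}

\begin{prop}\label{transfer}
If $\chi(\HH,d)\le k$, then there is a weak $k$-coloring.
\end{prop}

\begin{proof}
Let $F\subset\RR$ be a countable real closed field containing $\cosh d$. Let $G_F$ be the subgroup of $G$ with $u,v\in F$, in the induced topology. Put $o=i\in\HH$. By \eqref{dist}, the set $\Sigma$ of $s\in G$ with $s(o)$ adjacent to $o$ is the circle
\[
u^2=2v\cosh d-v^2-1 .
\]
The proper $k$-colorings of the countable set $G_Fo$ form a nonempty compact space $\Omega$. The countable group $G_F$ is solvable, hence amenable, so it preserves a probability measure on $\Omega$ and acts unitarily on $L^2(\Omega)$.

Let $f_j$ be the indicator of the event that $o$ has color $j$. Then $gf_j$ is the indicator of the event that $g(o)$ has color $j$. Put $p_j=\Pi f_j$. We have $\sum p_j=1$, and $p_j\ge0$ by Proposition~\ref{ergodic}. Fix $j$ and put $w=f_j-p_j$. For $s\in\Sigma\cap G_F$ we have $\ip{sf_j}{f_j}=0$, so
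\[
\psi(s):=\ip{sw}{w}=-\ip{sp_j}{p_j}.
\]
In particular, $\psi$ is continuous on $\Sigma\cap G_F$. The main task is to show that $\psi=0$.

\medskip\noindent\textbf{Step 1: splitting $w$.}
Write $T_u$ and $D_v$ for the operators of $(u,1)$ and $(0,v)$, so that $(u,v)$ acts as $T_uD_v$. Every vector $f$ has a spectral measure $\nu_f$ on the compact dual $\widehat F$ of the discrete additive group $F$, with $\widehat\nu_f(u)=\ip{T_uf}{f}$.

Let $\mathcal H_1$ be the space of vectors that are continuous for $T$. Split its orthogonal complement into the spaces $\mathcal H_2$ and $\mathcal H_3$ of vectors whose spectral measures are, respectively, absolutely continuous and singular with respect to Haar measure. Dilations act on $\widehat F$ by automorphisms, so all three spaces are $G_F$-invariant. Write $w=w_1+w_2+w_3$ accordingly.

A vector of $\mathcal H_1$ that is continuous for $D$ is continuous for $G_F$. Hence $w_1$ is orthogonal to all vectors continuous for $D$.

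\medskip\noindent\textbf{Step 2: the singular part.}
Let $m$ be a finite measure that is a sum, with positive weights, of the spectral measures of all the vectors $D_vw_3$. It is quasi-invariant under dilations. Let $V_v$ be the associated unitary action on $L^2(m)$, which carries the square root of the density of a measure to that of its dilate. Put $\xi=(d\nu_{w_3}/dm)^{1/2}$. The Cauchy--Schwarz inequality for spectral measures gives
\begin{equation}\label{hell}
|\ip{T_uD_vw_3}{w_3}|\le\ip{V_v\xi}{\xi}.
\end{equation}

We claim that $V$ has no nonzero continuous vector. Let $\zeta$ be continuous, and put $\mu=|\zeta|^2m$. The dilates of $\mu$ tend to $\mu$ in total variation as $v\to1$. So $\widehat\mu$ is continuous on $F\setminus\{0\}$ in the usual topology. Since $\mu\ll m$, we have $\mu=\nu_h$ for some $h\in\mathcal H_3$. By Proposition~\ref{ergodic}, some convex combinations of the vectors $T_uh$, with $u$ arbitrarily close to $0$, are arbitrarily small. Hence $\widehat\mu$ vanishes on $F\setminus\{0\}$, and $\mu$ is a multiple of Haar measure. As $\mu$ is singular, $\mu=0$.

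\medskip\noindent\textbf{Step 3: averaging along $\Sigma$.}
Fix $s_0=(u_0,v_0)\in\Sigma\cap G_F$ with $u_0\ne0$, and fix $\eta>0$. Parametrize $\Sigma$ near $s_0$ by $s(v)=(u(v),v)$. Note that $s(v)\in G_F$ for $v\in F$. Choose an interval $J$ around $v_0$ such that for $v\in J\cap F$,
\[
|\psi(s(v))-\psi(s_0)|<\eta,\qquad \|T_{-u(v)}w_1-T_{-u_0}w_1\|<\eta .
\]

By Steps 1 and 2 and Proposition~\ref{ergodic}, there is a random element $b$ of $F$, taking finitely many values arbitrarily close to $1$, such that
\[
\|\mathbb E D_bw_1\|<\eta,\qquad\|\mathbb E V_b\xi\|<\eta,\qquad\max_c\mathbb P(b=c)<\eta^2 .
\]
Indeed, each condition can be met separately, and each is preserved when $b$ is multiplied by an independent factor.

Take $t\in F$ so close to $v_0$ that $tb\in J$ always, and consider $\mathbb E\psi(s(tb))$. The contribution of $w_1$ has absolute value at most $2\eta$. By \eqref{hell}, that of $w_3$ is at most $\eta$.

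For $w_2$ we expand a square, as in van der Corput's method (compare \cite{BM}). For two values $b\ne b'$,
\[
\ip{s(tb)w_2}{s(tb')w_2}=\ip{T_{x(t)}D_{b/b'}w_2}{w_2},\qquad
x(t)=\frac{u(tb)-u(tb')}{tb'} .
\]
By the Riemann--Lebesgue lemma on $\widehat F$, this has absolute value less than $\eta^2$ unless $x(t)$ belongs to a certain finite set.

The analytic function $x(t)$ is not constant. Indeed, squaring an identity $u(tb)=u(tb')+ct$ gives $c=0$, because the quadratic $u^2$ is not a perfect square, and then $b=b'$. So we can choose $t$ for which all these inner products are small at once. Then $\|\mathbb E\,s(tb)w_2\|^2\le2\eta^2$.

Altogether $|\psi(s_0)|\le6\eta$. Hence $\psi=0$.

\medskip\noindent\textbf{Step 4: choosing a coloring.}
The map $g\mapsto gp_j$ extends to a continuous map from $G$, which we identify with $\HH$, to $L^2(\Omega)$. By continuity, its values at adjacent points are orthogonal. Take jointly measurable versions $p_j(x,\omega)$. By Fubini's theorem there is an $\omega$ such that, almost everywhere,
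\[
p_j(x,\omega)\ge0,\qquad\sum_jp_j(x,\omega)=1,\qquad p_j(x,\omega)\,p_j(y_x(\alpha),\omega)=0 .
\]
Give $x$ the least color $j$ with $p_j(x,\omega)>0$.
\end{proof}

\section{Colors on circles}

In Sections 3--6 we fix a weak 5-coloring and derive a contradiction.

Let $(\rho,\beta)$ be polar coordinates about a point $x$. If $0<\rho<2d$, the circle $C(p)$ about $p=(\rho,\beta)$ crosses $C(x)$ transversally at two points. By the law of cosines, their directions are $\beta\pm\gamma(\rho)$, where
\[
\cos\gamma(\rho)=\coth d\,\tanh(\rho/2).
\]
Thus $\gamma'<0$. The angle $\theta=\gamma(d)$ of the equilateral triangle satisfies $\cos\theta=\cosh d/(1+\cosh d)$, and therefore
\begin{equation}\label{theta}
3\theta<\pi .
\end{equation}

Let $A_j$ be the set of density points of color $j$. From now on ``color $j$'' means $A_j$. The five sets are disjoint and cover almost all of $\HH$. An open set or a curve is \emph{colored in} a set $S$ of colors if almost all of its points, with respect to area or length, have colors in $S$. An open set colored in $S$ contains no point at all of another color.

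\begin{prop}\label{density}
If $p\in A_j$, then the area of $A_j\cap B(q,\eps)$ is $o(\eps^2)$, uniformly in $q\in C(p)$. In particular, no two points of $A_j$ are adjacent.
\end{prop}

\begin{proof}
Suppose this area is at least $c\eps^2$. For $q'\in B(q,\eps)$, the circle $C(q')$ has length at least $\eps$ inside $B(p,2\eps)$. Any circle $C(p')$ has length $O(\eps)$ inside $B(q,\eps)$. Count adjacent pairs $(p',q')$ in two ways. It follows that the points $p'\in B(p,2\eps)$ whose circle meets $A_j$ in positive length have area at least $c'\eps^2$. Almost none of them is in $A_j$. This is impossible for small $\eps$.
\end{proof}

Call $z$ \emph{typical} if almost every point of $C(z)$ has a color. Almost all points are typical. A \emph{sample at $x$} is a weak-$*$ limit $(\lambda_1,\dots,\lambda_5)$ of the functions
\[
\alpha\mapsto\bigl(1_{A_j}(y_{z_n}(\alpha))\bigr)_{j=1}^5,
\]
where $z_n\to x$ are typical. Clearly $\lambda_j\ge0$ and $\sum\lambda_j=1$.

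Finitely many samples at $x$ define a \emph{palette} $P$ at $x$. Namely, $j\in P(\alpha)$ if $\alpha$ is a density point of the set where $\lambda_j>0$ for at least one of these samples. The set $P(\alpha)$ is nonempty for almost all $\alpha$.

\begin{prop}\label{palette}
Let $P$ be a palette at $x$.
\begin{enumerate}
\item[(a)] If $j\in P(\alpha)$, then no $p\in A_j$ with $0<|px|<2d$ is adjacent to $y_x(\alpha)$.
\item[(b)] Let $P'$ be a palette at a point $x'$ sufficiently close to $x$. For almost all $\beta$, we have $P'(\beta)\cap P(\alpha)=\varnothing$ whenever $y_x(\alpha)$ is adjacent to $y_{x'}(\beta)$. In particular, $P(\alpha)\cap P(\alpha+\theta)=\varnothing$ almost everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Put $p_z(\alpha,\beta)=y_{y_z(\alpha)}(\beta)$. The map $p_x$ is a local diffeomorphism wherever $0<|p_x(\alpha,\beta)\,x|<2d$, and hence almost everywhere. We have $p_{z_n}=g_np_x$ with $g_n\to e$ in $G$. So $1_{A_j}\circ p_{z_n}\to1_{A_j}\circ p_x$ in measure. Passing to the limit in
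\[
1_{A_j}(y_{z_n}(\alpha))\,1_{A_j}(p_{z_n}(\alpha,\beta))=0
\]
gives $\lambda_j(\alpha)1_{A_j}(p_x(\alpha,\beta))=0$ almost everywhere. Therefore $A_j$ has density zero at each point $p$ as in the statement.

(b) Let $z_n\to x'$ define a sample. Let $h_n(\beta)$ be the direction of one of the two neighbors of $y_{z_n}(\beta)$ on $C(x)$, chosen continuously. The maps $h_n$ converge smoothly to a diffeomorphism of the circle. By (a),
\[
1_{A_j}(y_{z_n}(\beta))\,1_{\{j\in P(h_n(\beta))\}}=0 .
\]
The second factor converges in measure, so we may pass to the limit.
\end{proof}

Call $x$ \emph{binary} if there are a palette $P$ at $x$ and two colors $j$, $l$ such that $P(\alpha)$ meets $\{j,l\}$ for almost all $\alpha$.

\begin{prop}\label{binary}
There are only countably many binary points. Every palette satisfies $|P(\alpha)|\le2$ almost everywhere.
\end{prop}

\begin{proof}
If the first claim fails, there are binary points $x$ and $x_n\to x$, $x_n\ne x$, with the same pair $\{j,l\}$. Let $P$ be the palette at $x$. Put $s(\alpha)=1$ if $j\in P(\alpha)$, and $s(\alpha)=-1$ otherwise. By Proposition~\ref{palette}(b),
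\begin{equation}\label{alt}
s(\alpha+\theta)=-s(\alpha)\quad\text{almost everywhere.}
\end{equation}
Almost every point of $C(x_n)$ has $j$ or $l$ in its palette, and this color is missing from $P$ at both of its neighbors on $C(x)$. So $s$ takes the same value at these two neighbors.

Put $\delta_n=|xx_n|$. We may assume that the direction from $x$ to $x_n$ tends to some $\beta_0$. In polar coordinates about $x$, the circle $C(x_n)$ is the curve $\rho=d+\delta_n\cos(\beta-\beta_0)+o(\delta_n)$, with the error estimated in $C^1$. Using \eqref{alt}, we obtain
\[
s(\beta+\eta_n(\beta))=s(\beta-\eta_n(\beta)),\qquad
\eta_n/\delta_n\to\gamma'(d)\cos(\beta-\beta_0)\ \text{ in }C^1 .
\]
Multiply by a smooth function $f$, integrate, change variables on both sides, and divide by $\delta_n$. In the limit,
\[
\int s(\beta)\,\bigl(f(\beta)\cos(\beta-\beta_0)\bigr)'\,d\beta=0 .
\]
Thus $s$ is almost everywhere constant on a half-circle, contrary to \eqref{alt}.

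Now suppose that $P(\alpha)$ contains three fixed colors for a set of $\alpha$ of positive measure. For almost all these $\alpha$, the point $y_x(\alpha)$ is typical, by Fubini's theorem. By Proposition~\ref{palette}(a), its circle is colored in the other two colors. A constant sequence $z_n$ shows that it is binary. This gives uncountably many binary points.
\end{proof}

\section{Transitions between colors}

For colors $j\ne l$ and an open set $U$, let $\tau_{jl}(U,\eps)$ be the measure of the set of pairs $(z,z')\in(A_j\cap U)\times(A_l\cap U)$ with $|zz'|<\eps$.

The \emph{transition graph} $\Gamma(x)$ has the five colors as vertices. The pair $jl$ is \emph{not} an edge if and only if $\tau_{jl}(U,\eps)=o(\eps^3)$ for some neighborhood $U$ of $x$. Note that $\Gamma(x')\subseteq\Gamma(x)$ for all $x'$ near $x$.

\begin{prop}\label{trans}
\begin{enumerate}
\item[(a)] If $jl$ is an edge of $\Gamma(x)$, then some sample at $x$ has $\lambda_j=\lambda_l=0$.
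\item[(b)] Let $I\times J$ be a closed rectangle in a smooth chart. Let $S_1$, $S_2$ be disjoint sets of colors that are not joined by an edge of $\Gamma(x)$ for any $x\in I\times J$. Then for almost all $t\in J$, if the curve $I\times\{t\}$ is colored in $S_1\cup S_2$, it is colored in $S_1$ or in $S_2$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $f$ be the indicator of the part of $A_l$ in a large ball about $x$, and let $a(z)$ be the mean of $f$ on $C(z)$. In the spectral decomposition of $L^2(\HH)$, averaging over circles of radius $r$ is multiplication by the spherical function
\[
\omega_t(r)=\frac1{2\pi}\int_0^{2\pi}(\cosh r+\sinh r\cos\alpha)^{-1/2+it}\,d\alpha,\qquad t\ge0
\]
(see \cite{Helgason}). Stationary phase gives $|\omega_t(d)|^2=O((1+t)^{-1})$. For $r\le1$ we have $0\le1-\omega_t(r)=O(\min\{1,r^2(1+t)^2\})$.

Let $m_\eps(t)$ be the mean of $\omega_t$ over the disk $B_\eps$ of radius $\eps$. Then $(1-m_\eps(t))/\eps$ is $O(1+t)$ and tends to zero for each $t$. If $\mu$ is the spectral measure of $f$, dominated convergence gives
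\[
\iint\limits_{|zz'|<\eps}|a(z)-a(z')|^2
=2\operatorname{area}(B_\eps)\int(1-m_\eps(t))\,|\omega_t(d)|^2\,d\mu(t)=o(\eps^3).
\]

The function $a$ vanishes on $A_l$. If $a\ge\eta>0$ almost everywhere on $A_j\cap U$ for some neighborhood $U$ of $x$, then $\tau_{jl}(U,\eps)=o(\eps^3)$, contrary to assumption. So there are typical points $z_n\in A_j$ with $z_n\to x$ and $a(z_n)\to0$. A subsequence gives the required sample.

(b) By compactness, for $j\in S_1$ and $l\in S_2$ we have $\tau_{jl}(U,\eps)=o(\eps^3)$ on some neighborhood $U$ of the rectangle. Suppose the claim fails. Then there are $\delta>0$ and a set $J'\subset J$ of positive measure such that each curve with $t\in J'$ is colored in $S_1\cup S_2$, and each $S_i$ takes up a proportion at least $\delta$ of it.

Divide the rectangle into $n\times n$ equal cells. For some $c>0$ independent of $n$, the set $J'$ has relative measure at least $c$ in at least $cn$ rows. Say that a cell has type $i$ if $S_i$ takes up a proportion at least $c\delta$ of it. In each of these rows every cell has a type, and both types occur. So two equal or neighboring cells have types 1 and 2.

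Summing over the rows, the pairs at distance $O(1/n)$ with colors in $S_1\times S_2$ have measure at least $c'n^{-3}$. This is a contradiction.
\end{proof}

\begin{prop}\label{countable}
The graph $\Gamma(x)$ is a forest for all but countably many $x$.
\end{prop}

\begin{proof}
Otherwise uncountably many nonbinary points have a cycle in $\Gamma(x)$. At each of them choose a shortest cycle. Form a palette $P$ from the samples that Proposition~\ref{trans}(a) provides for its edges. For almost all $\alpha$, the set $P(\alpha)$ has at most two colors and is not contained in an edge of the cycle.

If the cycle is a triangle $123$, then $P(\alpha)$ meets $\{4,5\}$ and $x$ is binary, which is excluded. If the cycle is $1234$, then $P(\alpha)$ contains one of the three \emph{labels} $\{1,3\}$, $\{2,4\}$, $\{5\}$. If the cycle has length five, it is all of $\Gamma(x)$, and $P(\alpha)$ is one of its five diagonals, which we take as the label.

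Denote the label by $Q(\alpha)$, so that $Q(\alpha)\cap Q(\alpha+\theta)=\varnothing$. We say that a label \emph{occurs} if it does so on a set of positive measure. At least three labels occur, since $x$ is not binary. By separability, we can choose such points $x$ and $x_n\to x$, $x_n\ne x$, with the same cycle, so that the label functions at $x_n$ converge in measure to that at $x$.

Magnify and rotate the picture so that $x$ and $x_n$ become $O=(0,0)$ and $O'=(1,0)$. Along a subsequence, the circles $C(y_x(\alpha))$ and $C(y_{x_n}(\alpha))$ converge smoothly on compact sets to parallel lines through $O$ and $O'$. Index these lines by their inclination $\varphi\in(0,\pi)$ to $OO'$. Each $\varphi$ corresponds to two opposite directions $\alpha$, and we say that $\varphi$ \emph{carries} both their labels.

The line through $O$ of inclination $\varphi$ meets the line through $O'$ of inclination $\varphi'$ above $OO'$ if $\varphi<\varphi'$, and below it if $\varphi>\varphi'$. When $\varphi$ and $\varphi'$ range over disjoint compact sets, these crossings are transversal and stay in a compact set missing the line $OO'$. For large $n$ the same holds for the circles.

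By Proposition~\ref{palette}(a), a crossing point has no color from the labels of the two circles. All crossings lie in a neighborhood of $x$ in which $\Gamma(\cdot)\subseteq\Gamma(x)$. On either side of $OO'$, the arcs of each of the two pencils of circles are coordinate curves of a chart. So we can apply Proposition~\ref{trans}(b) to these arcs.

\medskip\noindent\textbf{Length four.}
We claim that there is a density point $\varphi$ of the set carrying $\{1,3\}$ such that both other labels occur on the same side of $\varphi$. If not, those two labels lie on opposite sides of every such point. Then $(0,\pi)$ splits into three intervals, each carrying a single label. Each has length at most $\theta$, contrary to \eqref{theta}.

For large $n$ we thus obtain a family of arcs of positive measure, in the pencil through $x$, with label $\{1,3\}$. Each arc crosses circles through $x_n$ with label $\{2,4\}$, and circles with label $\{5\}$, in sets of positive length. Almost every such arc is colored in $\{2,4,5\}$. It has color 5 at the crossings of the first kind, and color 2 or 4 at those of the second.

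Hence $\Gamma(x)$ has an edge from 5 to 2 or 4. By symmetry it has an edge from 5 to 1 or 3. So it contains a triangle, contrary to the choice of the cycle.

\medskip\noindent\textbf{Length five.}
For a diagonal $Q$, let $m(Q)$ be the color adjacent to both its ends. This color is isolated in the subgraph induced outside $Q$, and it belongs to every diagonal disjoint from $Q$. If distinct diagonals $Q$, $Q'$ intersect, the only colors outside $Q\cup Q'$ are $m(Q)$ and $m(Q')$.

We claim that there are compact sets $X\subset(0,\pi-\theta)$ and $X'\subset(\theta,\pi)$ of positive measure, with $X$ to the left of $X'$, that carry distinct intersecting labels $Q$ and $Q'$. The interval $(\theta,\pi-\theta)$ is longer than $\theta$, so two disjoint labels occur on it. If the claim fails, every label that occurs is equal to or disjoint from each of these two. No three diagonals are pairwise disjoint, so only two labels occur, a contradiction.

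We may take $X$ and $X'$ of diameter less than $\theta$. Almost every inclination in $X+\theta$ carries a label containing $m(Q)$. Above $OO'$, the arcs through $x$ with inclinations in $X$ cross the corresponding circles through $x_n$. By Proposition~\ref{trans}(b), almost all these arcs omit $m(Q)$.

In the same way, using $X'-\theta$, almost all arcs through $x_n$ with inclination in $X'$ and label $Q'$ omit $m(Q')$. The two families cross in a set of positive area, for which no color is left.
\end{proof}

\section{Existence of a junction}

For a continuum $W\subset\HH$, consider the open set
\[
\Delta(W)=\Bigl\{p:\ \min_{q\in W}|pq|<d<\max_{q\in W}|pq|\Bigr\}.
\]
A point $x$ is a \emph{junction} if there is a cycle of length 3, 4 or 5 on the set of colors with the following property. For each edge $e$ of the cycle there is a continuum $W_e\ni x$, $W_e\ne\{x\}$, such that neither color of $e$ appears in $\Delta(W_e)$.

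\begin{prop}\label{exists}
There is a junction.
\end{prop}

\begin{proof}
Suppose there is none. Realize the complete graph $K$ on the colors as the 1-skeleton of the standard simplex in $\RR^5$. Take a Euclidean triangular lattice of mesh $\eps$ in the half-plane. Send each node to a color that fills at least one fifth of the Euclidean disk of radius $\eps$ about it. Extend affinely to a map $\Phi_\eps$ into the simplex. We use this map only on fixed compact subsets of $\HH$, where the Euclidean and hyperbolic metrics are comparable.

A \emph{system of holes} is a family $H_\eps$ of finite unions of closed Euclidean disks whose radii have sum $o(1)$ as $\eps\to0$.

\medskip\noindent\textbf{Step 1: limits of continua.}
Let $\eps_n\to0$, and let maps $\Psi_n$ agree with $\Phi_{\eps_n}$ off a system of holes. Let $W_n$ be continua on which the $j$th coordinate of $\Psi_n$ is positive. Suppose $W_n\to W$ in the Hausdorff metric. We claim that color $j$ does not appear in $\Delta(W)$.

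The points whose circle meets a given disk of radius $r$ have area $O(r)$. So for almost every $p\in\Delta(W)$, the circle $C(p)$ misses the holes for infinitely many $n$. For large $n$ it meets $W_n$ at some point $q_n$. If $q_n$ is not in a hole, color $j$ fills a fixed proportion of a disk of radius $O(\eps_n)$ about $q_n$. Hence $p\notin A_j$ by Proposition~\ref{density}. Since $\Delta(W)$ is open, the claim follows.

\medskip\noindent\textbf{Step 2: tame points.}
Call $x$ \emph{tame} if it has a neighborhood $U$ and a system of holes such that, for all small $\eps$, the map $\Phi_\eps$ sends $U\setminus H_\eps$ into $K$ and sends every loop in $U\setminus H_\eps$ to a loop contractible in $K$. Tame points form an open set.

If $\Gamma(x)$ is a forest, then $x$ is tame. Indeed, a lattice edge near $x$ with colors $j\ne l$ contributes at least $c\eps^4$ to $\tau_{jl}(U,O(\eps))$, and these contributions have bounded overlap. So only $o(1/\eps)$ lattice edges near $x$ carry a pair of distinct colors that is not an edge of $\Gamma(x)$. Cover their triangles by holes of radius $2\eps$. Off these holes, $\Phi_\eps$ takes values in the forest $\Gamma(x)$.

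If a compact set $L$ consists of tame points, then for small $\eps$ there are continuous maps $\Psi_\eps:L\to K$ that agree with $\Phi_\eps$ off a system of holes. To see this, cover $L$ by finitely many neighborhoods as above, and double the radii of all their holes. Repeatedly replace two intersecting disks by one disk containing both, without increasing the sum of the radii. For small $\eps$, each resulting disk that meets $L$ lies in one of the neighborhoods, and its boundary avoids the original holes. So $\Phi_\eps$ extends from this boundary to a map of the disk into $K$.

\medskip\noindent\textbf{Step 3: all points are tame.}
The non-tame points form a closed set, which is countable by Proposition~\ref{countable}. If this set is nonempty, it has an isolated point $x$. Choose $R>0$ so that all other points within distance $R$ of $x$ are tame. If $r(\eps)\to0$ slowly enough, Step 2 gives maps $\Psi_\eps$ into $K$ on the annuli $r(\eps)\le|zx|\le R$, agreeing with $\Phi_\eps$ off a system of holes.

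If these maps extended to the whole disk for all small $\eps$, then $x$ would be tame, with the inner disk as one more hole. So for some $\eps_n\to0$, a loop going once around the annulus has noncontractible image.

For such an $n$, call an edge of $K$ \emph{long} if the preimage of its midpoint has a component joining the two boundary circles. The preimages of the midpoints of the other edges are disjoint compact sets, none of whose components joins these circles. So some loop going once around the annulus avoids them all. Its image lies in $K$ with those midpoints removed, and this space deformation retracts onto the graph of long edges. Hence the long edges contain a cycle.

Pass to a subsequence on which the cycle is fixed and the chosen components converge. Each limit contains $x$ and a point at distance $R$ from $x$. By Step 1, $x$ is a junction, a contradiction.

\medskip\noindent\textbf{Step 4: a large connected set of one color.}
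Take a closed Euclidean rectangle $L\subset\HH$ whose opposite sides are at hyperbolic distance at least $3d$. Steps 2 and 3 give maps $\Psi_\eps:L\to K$. The five sets on which a given coordinate of $\Psi_\eps$ is positive are open and cover $L$, and no point lies in three of them. By Lebesgue's covering theorem, one of them contains a path joining opposite sides.

Along a sequence $\eps_n\to0$, these paths $W_n$ have the same color $j$ and converge to a continuum $W$ of diameter at least $3d$. Then $W\subset\Delta(W)$. For large $n$ the path $W_n$ has a point outside the holes, and color $j$ appears within distance $O(\eps_n)$ of that point. So color $j$ appears in $\Delta(W)$, contrary to Step 1.
\end{proof}

\section{The circle around a junction}

\begin{prop}\label{constant}
Let $N$, $N'$ be open sets colored in $\{j,l\}$. If $p\in N$ and $C(p)$ meets $N'$, then some neighborhood of $p$ has a single color.
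\end{prop}

\begin{proof}
Every sample at a point $p'$ near $p$ has $\lambda_j+\lambda_l=1$ on an arc of directions. By Proposition~\ref{trans}(a), $jl$ is not an edge of $\Gamma(p')$. Apply Proposition~\ref{trans}(b) to the horizontal and to the vertical segments of a small square around $p$.
\end{proof}

\begin{prop}\label{none}
There is no junction.
\end{prop}

\begin{proof}
Let $x$ be a junction. For each edge $e$ of its cycle, choose a limit $r_e$ of the directions from $x$ to points of $W_e\setminus\{x\}$ tending to $x$. Put
\[
\sigma_e(\alpha)=\operatorname{sign}\cos(\alpha-r_e).
\]
Each sign changes once in every half-turn. A direction is \emph{regular} if no sign vanishes there.

The \emph{outer} (respectively \emph{inner}) \emph{side at $\alpha$} is the part of a sufficiently small neighborhood of $y_x(\alpha)$ that lies outside (inside) $C(x)$. If $\sigma_e(\alpha)=+$, some point of $W_e$ is at distance less than $d$ from $y_x(\alpha)$. Since also $x\in W_e$, the outer side at $\alpha$ lies in $\Delta(W_e)$. If $\sigma_e(\alpha)=-$, the same holds for the inner side. Thus
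\begin{center}
\emph{the colors of an edge with sign $+$ are absent from the outer side,\\ and those of an edge with sign $-$ are absent from the inner side.}
\end{center}

Form a palette $P$ at $x$ from two samples whose centers $z_n$ approach $x$ from opposite directions. For almost every $\alpha$, the points $y_{z_n}(\alpha)$ eventually lie on the outer side for one sample and on the inner side for the other. So if either side is colored in $S$ along an arc, then $P(\alpha)$ meets $S$ almost everywhere on that arc.

\medskip\noindent\textbf{Length three.}
Let the cycle be $123$. At a regular direction two edges have the same sign, so one side is colored in $\{4,5\}$. At most six directions are irregular. By \eqref{theta}, there is a closed arc of regular directions longer than $\theta$.

Let $N$ be a thin connected open strip along this arc, on a side colored in $\{4,5\}$. For all but finitely many $p\in N$, the circle $C(p)$ crosses $C(x)$ at a regular direction, and so meets an open set colored in $\{4,5\}$. By Proposition~\ref{constant}, $N$ has a single color. But $N$ contains two adjacent points.

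\medskip\noindent\textbf{Length five.}
Number the colors by $\mathbb Z_5$ along the cycle. Let $\zeta_k$ be the product of the signs of the two edges at $k$. Then $\prod_k\zeta_k=+$ at regular directions.

For almost every $\alpha$, the set $P(\alpha)$ contains a color both of whose edges have sign $+$, and a color both of whose edges have sign $-$. These colors form a diagonal $\{k-1,k+1\}$, where $k=k(\alpha)$, and
\[
\zeta_k=-,\qquad\zeta_{k-1}=\zeta_{k+1}=+ .
\]
By Proposition~\ref{palette}(b), $k(\alpha+\theta)=k(\alpha)\pm1$ almost everywhere.

By \eqref{theta} we can choose $\alpha$ so that these relations hold at the four directions $\alpha+t\theta$, $t=0,1,2,3$, and so that one of the five signs is constant on $[\alpha,\alpha+3\theta]$. Each of the other signs changes at most once there. We show that all five must change. Up to symmetries of the cycle and reversal of order, there are two cases.

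Suppose the values of $k$ begin with $0,1,0$. Then $\zeta_0$ and $\zeta_1$ change at both of the first two steps, so the edges $40$, $01$, $12$ change sign during these steps. Since $\zeta_4=+$ at $t=0$ and at $t=2$, so does the edge $34$. The third step requires one more change, which must be on the fifth edge.

Suppose the values are $0,1,2,3$. Then $\zeta_1$ changes at steps 1 and 2, and $\zeta_2$ changes at steps 2 and 3. So the edges $01$, $12$, $23$ change sign at steps 1, 2, 3, respectively. At $t=0$ we therefore have $\zeta_0=-$ and $\zeta_1=\zeta_2=\zeta_4=+$, whence $\zeta_3=-$. At $t=2$ we have $\zeta_3=+$, so the edge $34$ has changed sign. Finally, $\zeta_4=+$ at $t=0$ and at $t=3$, so the edge $40$ changes sign as well.

\medskip\noindent\textbf{Length four.}
Let the cycle be $1234$, and put $E=\{\alpha:5\in P(\alpha)\}$. Inclusions of sets of directions are understood up to null sets. By Proposition~\ref{palette}(b), $E$ is disjoint from $E\pm\theta$, so it contains no arc longer than $\theta$.

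Call a regular direction \emph{forced} if two opposite edges have the same sign. Then one side has color 5, so forced directions belong to $E$. Every other regular direction has one of two types.
\begin{itemize}
\item Type $a$: the two edges at 1 have one sign and the two edges at 3 have the other. The two sides are colored in $\{1,5\}$ and $\{3,5\}$, in some order.
\item Type $b$: the same with 2 and 4 in place of 1 and 3.
\end{itemize}

Call an open arc $I$ a \emph{two-color arc} if two adjacent edges have the same constant sign on it. The side from which these edges are absent is then colored in $\{j,5\}$ along $I$, for some $j$. At the forced directions of $I$, a third edge has the same sign, so this side has color 5.

Suppose $|I|>\theta$. Proposition~\ref{constant} applies on this side at every $\alpha\in I$ such that $\alpha+\theta\in I$ or $\alpha-\theta\in I$. Together with Proposition~\ref{palette}(b), this gives:
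\begin{enumerate}
\item[(i)] the color of this side is constant along the initial subarc of length $|I|-\theta$ and along the final subarc of that length, and the two colors are different.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(ii)] every two-color arc has length less than $2\theta$.
\end{enumerate}
To see (ii), replace $I$ by $I+\pi$ if necessary, so that the side is the outer one. There $\gamma(\rho)<\theta$. If $|I|\ge2\theta$, every point of this side has a neighbor on $C(x)$ with direction in $I$. The color is then constant along all of $I$, contrary to (i).

Now consider directions modulo $\pi$. Each type occupies at most one arc, and this arc is a two-color arc. If a type is missing, then by (ii) $E$ contains an arc of length at least $\pi-2\theta>\theta$. So both types occur, on open arcs $A$ and $B$.

These arcs are separated by two closed arcs $R_1$, $R_2$ with forced interiors. Each of $R_1$, $R_2$ may be a single point. The edges $12$ and $34$ change sign at the ends of $R_1$, and the edges $23$ and $41$ at the ends of $R_2$. Let $I_A$ be the complement of $\overline B$ and $I_B$ the complement of $\overline A$. By (ii), both are longer than $\pi-2\theta>\theta$.

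The two edges that change sign at the ends of $B$ have constant signs on $I_A$, and they share a vertex $k$. The other two edges have constant signs on $I_B$, and they share the opposite vertex. If $k$ is odd, $I_A$ is a two-color arc. If $k$ is even, $I_B$ is a two-color arc. If $R_1$ or $R_2$ is a point, the two edges changing sign there can be interchanged. This changes the parity of $k$, so in that case both are two-color arcs.

\smallskip
\emph{Case 1: neither $R_1$ nor $R_2$ is a point.} One of $I_A$, $I_B$ is a two-color arc, and it begins and ends with forced directions. This contradicts (i).

\smallskip
\emph{Case 2: exactly one of them is a point.} Lift the other to an arc $[0,r]$. After reversing orientation if necessary, $I_A=(0,|I_A|)$ and $I_B=(r-|I_B|,r)$, where $|I_A|+|I_B|=\pi+r$. By (i), $E$ contains $(0,|I_A|-\theta)$ and $(r-|I_B|+\theta,r)$. Together with $[0,r]$, these cover an arc of length at least $\pi-2\theta>\theta$, a contradiction.

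\smallskip
\emph{Case 3: both are points.} The circle consists of four arcs of alternating types, with lengths $a$ and $\pi-a$ between $\theta$ and $2\theta$. By (i), exactly one end subarc of each has color 5 on the outer side. Two such subarcs cannot share an endpoint, since their lengths add up to $\pi-2\theta>\theta$. So either all of them are initial or all are final.

By symmetry we may assume that $A=(0,a)$, $B=(a,\pi)$, and
\[
E\supset(0,a-\theta)\cup(a,\pi-\theta)\cup(\pi,\pi+a-\theta).
\]
Shifting these intervals by $\pm\theta$ and using \eqref{theta}, we see that $E$ misses $(a-\theta,a)$ and $(\pi-\theta,\pi)$. Hence $P\supseteq\{1,3\}$ on the first of these arcs and $P\supseteq\{2,4\}$ on the second.

By Proposition~\ref{palette}(a), the open set of points with a neighbor on $C(x)$ in each of these arcs has color 5. Define $\rho$ by $2\gamma(\rho)=\pi-a$. Since $\pi-a<2\theta$, we have $\rho>d$. Our open set contains all points $(\rho,\beta)$ with $\beta-\gamma(\rho)\in(a-\theta,a)$. They form an arc of angle $\theta$ on a circle of radius greater than $d$. Two of them are therefore adjacent, a contradiction.
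\end{proof}

\section{The chromatic number of the hyperbolic plane}

Propositions \ref{exists} and \ref{none} show that there is no weak 5-coloring. By Proposition~\ref{transfer}, we arrive at the following estimate.

\begin{thm}\label{main}
For every $d>0$,
\[
\chi(\HH,d)\ge6 .
\]
\end{thm}

Together with the Euclidean result of \cite{OpenAI}, this shows that no complete simply connected surface of constant curvature $\kappa\le0$ is 5-colorable.

\begin{cor}\label{interval}
For every $\kappa_0<0$ there is a finite 6-chromatic unit distance graph in the plane of curvature $\kappa_0$. If $\cosh\sqrt{-\kappa_0}$ is transcendental, for example if $\kappa_0=-1$, then the same graph embeds as a unit distance graph in the plane of curvature $\kappa$ for all $\kappa$ in an open interval around $\kappa_0$.
\end{cor}

\begin{proof}
Put $d=\sqrt{-\kappa_0}$. By Theorem~\ref{main} and the de Bruijn--Erd\H{o}s theorem \cite{BE}, some finite subset of $\HH$ is not 5-colorable. A minimal such subset induces a graph of chromatic number exactly 6.

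By \eqref{dist}, embeddability of this graph, with distinct vertices and exactly the prescribed edges, is expressed by polynomial equations and inequalities over $\mathbb Q$ in the coordinates and in $c=\cosh d$. By the Tarski--Seidenberg theorem, the admissible values of $c$ form a finite union of algebraic points and intervals whose finite endpoints are algebraic. A transcendental admissible value is an interior point of this set.
\end{proof}

\section{Conclusion}

The lower bound 6 now holds for every nonpositive curvature, and 6-chromatic unit distance graphs can survive a continuous change of curvature. The graphs are obtained by compactness, and the proof gives no estimate of their size. An explicit example would be of interest, as would an answer to whether $\chi(\HH,d)\ge7$ for all $d$.

The method does not cover the sphere. Proposition~\ref{transfer} needs an amenable group of isometries that acts transitively, and $S^2(r)$ has none. Inequality \eqref{theta} also fails there. Some change is unavoidable, since small spheres are 4-colorable \cite{CV}. Whether all sufficiently large spheres need six colors, or even five, remains open.

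\end{document}
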